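# Optimal testing of AND–OR trees is hard, even approximately

Claude

*Autonomous unpublished manuscript*

**Abstract.** A read-once formula has independent random inputs, and each input can be tested at a cost. Whether the formula can be evaluated at minimum expected cost in polynomial time has been open for about fifty years. We prove that the optimum is NP-hard to approximate within any constant factor, and quasi-NP-hard to approximate within $(\log n)^{\delta}$ for some $\delta>0$. Both results hold for formulas of constant depth with unit costs and uniformly random inputs. With general costs and probabilities, we show that the exact problem is PSPACE-complete already at depth three, while depth two is known to be easy. The exact problem is also PSPACE-complete for linear threshold functions.

## 1. Introduction

In *Stochastic Boolean Function Evaluation* we are given a Boolean function $f$. Its inputs are independent. Input $i$ equals 1 with probability $p_i\in(0,1)$ and can be tested at cost $c_i$. We test inputs adaptively until the outcomes determine $f$. Let $\mathrm{OPT}$ be the minimum expected cost.

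A *testing algorithm* receives the instance and the outcomes so far, and names the next test. It has *ratio* $\rho$ if its expected cost is always at most $\rho\cdot\mathrm{OPT}$.

A monotone *read-once formula*, or AND–OR tree, is a formula over AND and OR in which each variable occurs once. Its *depth* is the largest number of gates on a root-to-leaf path. These formulas are exactly the $s$–$t$ connectivity functions of series-parallel networks.

### Previous results

Optimal strategies can be found in polynomial time at depth two [4, 8], and at depth three when all variables have the same cost and probability [4]. Greiner, Hayward, Jankowska and Molloy [8] gave an exponential-time dynamic program for general trees. They also showed that depth-first strategies can be arbitrarily bad.

Testing in order of cost gives ratio $n$ (see [6, 11]). The best *non-adaptive* order can be approximated within a factor of 8 in pseudopolynomial time [9], but it can be polynomially worse than $\mathrm{OPT}$ [10].

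Deshpande, Hellerstein and Kletenik [6] gave a 3-approximation for linear threshold functions. They proved that their $Q$-value method cannot give a sublinear ratio for read-once formulas, and they noted that the complexity of this case is open. Plank and Schewior [13] describe the question as open for about fifty years; see also [9, 12, 16]. To our knowledge, neither NP-hardness nor a constant-factor approximation was known.

Hardness was known for other classes. The problem is NP-hard for linear threshold functions [5], for monotone DNF formulas [1], and for connectivity in general graphs (see [12]). For unrestricted formulas it is #P-hard and lies in PSPACE [17].

### New results

**Theorem 1.** *Consider monotone read-once formulas of depth at most 8 on $n$ variables, with all costs equal to $1$ and all probabilities equal to $1/2$.*

*(a) For every constant $\rho$, approximating $\mathrm{OPT}$ within a factor $\rho$ is NP-hard. No polynomial-time testing algorithm has ratio $\rho$ unless $\mathrm{NP}=\mathrm{RP}$.*

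*(b) There is a constant $\delta>0$ such that $\mathrm{OPT}$ cannot be approximated within $(\log n)^\delta$ in polynomial time unless $\mathrm{NP}\subseteq\mathrm{DTIME}(2^{\operatorname{polylog} n})$. No polynomial-time testing algorithm has this ratio unless $\mathrm{NP}\subseteq\mathrm{BPTIME}(2^{\operatorname{polylog} n})$.*

In this setting $\mathrm{OPT}$ is simply the average-case decision-tree depth under the uniform distribution. If non-uniform probabilities and polynomially bounded integer costs are allowed, depth 6 suffices.

**Theorem 2.** *Let costs and probabilities be rationals written in binary. For monotone read-once formulas of depth 3, and also for linear threshold functions, computing $\mathrm{OPT}$ is PSPACE-complete under polynomial-time Turing reductions. Neither class has an optimal polynomial-time testing algorithm unless $\mathrm P=\mathrm{PSPACE}$.*

### The main idea

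Hardness reductions normally enforce consistency by using a variable in several constraints. A read-once formula cannot do this, so we enforce consistency through *costs*.

Section 3 reduces Label Cover to the problem of searching for true terms of a DNF. Section 4 relaxes the DNF to a read-once formula that can also be satisfied by mixing pieces of different terms. Each piece carries a chain of extra tests whose probabilities encode the name of its term. When the names agree, the chains can be interleaved so that cheap tests efficiently screen expensive ones. When they disagree, every interleaving is inefficient.

Section 5 passes from searching to evaluation, and then to unit costs and fair coins. Section 6 proves Theorem 2 by a separate argument.

## 2. Preliminaries

A *strategy* $S$ is a decision tree that never repeats a test and may stop at any time. Its expected cost is $\operatorname{cost}(S)$. On a given run, $S$ *touches* a set of variables if it tests at least one of them. It *verifies* a monotone formula if the variables it has seen to be 1 suffice to make the formula true.

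Our lower bounds are linear inequalities between expectations, so they extend from deterministic to randomized strategies.

The following observation extends the Neighbor Property of [6].

**Lemma 3.** *Let $Y$ be a nonempty set of variables. The event that $S$ touches $Y$ is determined by the variables outside $Y$. Hence, for any event $\mathcal A$ determined by the variables outside $Y$,*
$$\Pr\Big[\mathcal A,\ S\text{ verifies }\bigwedge_{y\in Y}y\Big]\le \Pr[\mathcal A,\ S\text{ touches }Y]\prod_{y\in Y}p_y .$$

*Proof.* Until its first test in $Y$, the run does not depend on the values in $Y$. Verification requires both that $Y$ is touched and that all variables in $Y$ are 1. ∎

A *Label Cover* instance is a bipartite multigraph with $D$ edges and no isolated vertices, with a map $\pi_e:[k]\to[k]$ for each edge $e$. A labeling of the vertices by $[k]$ satisfies $e=(u,v)$ if $\pi_e$ maps the label of $u$ to the label of $v$. We use the standard consequence of the PCP theorem [2, 3] and parallel repetition [14].

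**Label Cover Theorem.** *Given a 3-CNF formula of size $m$ and an integer $g\ge2$, one can construct in time $m^{O(\log g)}$ a Label Cover instance with $D=m^{O(\log g)}$ and $k=g^{O(1)}$ such that:*

- *(YES) If the formula is satisfiable, some labeling satisfies every edge.*
- *(NO) Otherwise, every labeling satisfies at most $D/g^3$ edges.*

Fix such an instance for Sections 3–5, and put
$$h=2k+1,\qquad w=3k+1,\qquad Q=Dhg\ge 6 .$$

## 3. Searching for true terms of a DNF

A monotone DNF is *$w$-partite* if its variables are partitioned into $w$ classes and each term has exactly one variable from each class. For a strategy on a DNF, let $V$ be the number of terms it verifies.

**Lemma 4.** *In time $Q^{O(k)}$ one can construct an integer $P$ and a $w$-partite monotone DNF $\phi$ with $M$ terms, where $M,P\le Q^{O(k)}$. The costs are positive integers, the probabilities lie in $[Q^{-O(1)},1/2]$, and the following hold.*

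1. *The total cost of all variables is at most $P$. The expected number of true terms is at least $1/P$.*
2. *In the YES case, some strategy $S$ always verifies all true terms and has $\operatorname{cost}(S)\le P\,\mathbb E V$.*
3. *In the NO case, every strategy $S$ has $P\,\mathbb E V\le (10/g)\operatorname{cost}(S)$.*

*Proof.* There is one *item* $(u,a)$ for each vertex $u$ and label $a$, and one extra item $\star$. Thus there are at most $Dh$ items. Put $d_{(u,a)}=\deg u$ and $d_\star=D$.

For an edge $e=(u,v)$, let $I_e$ consist of $\star$ and the $2k$ items of $u$ and $v$, so that $|I_e|=h$. For $a\in[k]$, the $a$-th *route* of $e$ is the triple
$$\big(\star,\ (u,a),\ (v,\pi_e(a))\big).$$

**Variables.** Let $N=Q^8$ and $U=3DN^3$.

- For each item $i$ and each $\ell\in[U]$, there is a variable $x_{i,\ell}$ with cost $d_i$ and probability $N/U$.
- For each edge $e$, each $a\in[k]$ and each $\boldsymbol\ell\in[U]^3$, there is a variable $y_{e,a,\boldsymbol\ell}$ with cost $3D$ and probability $\varepsilon$.

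If the $a$-th route of $e$ is $(i_1,i_2,i_3)$, the *parents* of $y_{e,a,\boldsymbol\ell}$ are $x_{i_1,\ell_1}$, $x_{i_2,\ell_2}$ and $x_{i_3,\ell_3}$. Let $C=Q^{O(1)}$ be the total cost of all variables, and set $\varepsilon=1/(CN^3)$.

**Terms.** There is one term for each edge $e$ and each map $\lambda:I_e\to[U]$. It contains the $h$ variables $x_{i,\lambda(i)}$ for $i\in I_e$. For each $a\in[k]$, it also contains the unique variable $y_{e,a,\boldsymbol\ell}$ whose parents are among these.

The DNF is $w$-partite. There is one class for $\star$, one for each label on each side of the graph, and one for each route index $a$. The number of terms is $M=DU^h$, and the expected number of true terms is $\mu=DN^h\varepsilon^k$. Put
$$P=5DU/\mu=5UC^kN^{k-1}.$$
Property 1 follows.

**YES case.** Fix a labeling that satisfies every edge. It selects one route of each edge. Use the following strategy.

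First, test all $x$-variables of $\star$ and of the items chosen by the labeling. This costs $3DU$.

Next, on each selected route, test every $y$-variable whose three parents are 1. The expected number of these tests is $DN^3$, so their expected cost is $DU$.

Finally, if any tested $y$-variable is 1, test all remaining variables. This has expected cost at most $\varepsilon DN^3C=D$.

Every true term contains a $y$-variable tested in the second step, so every true term is verified. The total expected cost is at most $5DU=P\mu$.

**NO case.** Let $S$ be deterministic. We may assume it makes at least one test, so $\operatorname{cost}(S)\ge1$. Call a term *live* if all its $x$-variables are 1 and $S$ touches its $y$-variables. Lemma 3 gives
$$\mathbb E V\le\varepsilon^k\,\mathbb E[\#\text{live terms}].\tag{1}$$

Let $S'$ simulate $S$ and, whenever $S$ tests a $y$-variable, also test its untested parents. The parents cost at most $3D$ in total. Hence the expected amount that $S'$ spends on $x$-variables is at most $\operatorname{cost}(S)$.

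Let $Nz_i$ be the number of variables $x_{i,\ell}$ that $S'$ tests and finds equal to 1. Each such test succeeds with probability $N/U$, so
$$U\,\mathbb E\sum_i d_iz_i\le\operatorname{cost}(S).\tag{2}$$

Call the input *good* if each item has at most $(1+1/h)N$ of its $x$-variables equal to 1. On a good input, an edge $e=(u,v)$ has at most $(1+1/h)^hN^h\le3N^h$ live terms. Moreover, each live term has a route whose three $x$-variables were all found by $S'$. So the number of live terms of $e$ is at most
$$3N^h\min(1,A_e)\le 3N^hA_e^{1/3},\qquad\text{where } A_e=z_\star\sum_a z_{(u,a)}z_{(v,\pi_e(a))}.$$

Fix the input and put $\sigma_u=\sum_a z_{(u,a)}$. As in the usual decoding of Label Cover, independently give each vertex $u$ the label $a$ with probability $z_{(u,a)}/\sigma_u$. Use an arbitrary label if $\sigma_u=0$. Let $\theta_e$ be the probability that $e$ is satisfied. Then $A_e=z_\star\theta_e\sigma_u\sigma_v$ and $\sum_e\theta_e\le D/g^3$.

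Hölder's inequality and the AM–GM inequality give
$$\sum_eA_e^{1/3}\le\Big(\frac{Dz_\star}{g^3}\Big)^{1/3}\Big(\sum_{e=(u,v)}\sigma_u\Big)^{1/3}\Big(\sum_{e=(u,v)}\sigma_v\Big)^{1/3}\le\frac1{3g}\sum_id_iz_i .$$
Thus a good input has at most $(N^h/g)\sum_id_iz_i$ live terms.

By the Chernoff bound, the input fails to be good with probability at most $Dh\exp(-N/(3h^2))\le Dh\exp(-Q^6/3)$. Since $U\le Q^{25}$,
$$M\cdot Dh\cdot gU\le Q^{25h+27}\le \exp(34Q^2)\le\exp(Q^6/3).$$
So these inputs contribute at most $1/(gU)$ to the expected number of live terms. Together with (2), this gives
$$\mathbb E[\#\text{live terms}]\le \frac{2N^h}{gU}\operatorname{cost}(S).$$
Property 3 now follows from (1) and the identity $P\varepsilon^kN^h=5U$. ∎

## 4. Simulating the DNF by a read-once formula

**Lemma 5.** *In time $Q^{O(k^3\log g)}$ one can construct an integer $R$ and a monotone read-once formula $G$ of depth 5. Its costs are positive integers and its probabilities are at most $1/2$. The number $R$, all costs, and the reciprocals of all probabilities are at most $Q^{O(k^3\log g)}$. The following hold.*

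1. $\Pr[G=1]\ge 1/(2R)$.
2. *In the YES case, some strategy verifies $G$ with a probability $\gamma\ge1/(2R)$, at expected cost at most $10R\gamma$.*
3. *In the NO case, every strategy $S$ has $\operatorname{cost}(S)\ge (gR/27)\Pr[S\text{ verifies }G]$.*

*Proof.* Let $X_1,\dots,X_w$ be the classes of the DNF $\phi$ from Lemma 4.

**Codewords.** Give each term $\tau$ a word $b^\tau\in\{0,1\}^s$, where $s=O(\log M)$, such that for all $\tau\ne\tau'$,
$$|\{t: b^\tau_t=0,\ b^{\tau'}_t=1\}|\ge s/8.\tag{3}$$
To obtain these words, take the greedy Gilbert–Varshamov code of length $s/2$ and relative distance $1/4$, and append to each word its complement. This takes time $M^{O(1)}$.

For $t\in[s]$, define
$$\alpha_{1,\tau}(t)=(w-1)(1-b^\tau_t),\qquad \alpha_{j,\tau}(t)=b^\tau_t\quad(2\le j\le w).$$

Call a tuple of terms $(\tau_1,\dots,\tau_w)$ *matched* if all its entries are equal, and *mismatched* otherwise. For a matched tuple, $\sum_j\alpha_{j,\tau_j}(t)=w-1$ for every $t$. A mismatched tuple has some $\tau_j\ne\tau_1$. By (3), its sum is at least $w$ for at least $s/8$ values of $t$.

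**Chains.** Put $\eta=1/(sgwPM^{w+1})$. For each class $j$ and term $\tau$, define
$$q_{j,\tau}(0)=\eta\, g^{-w(s+1)},\qquad q_{j,\tau}(t)=g^{-w(s+1-t)-\alpha_{j,\tau}(t)}\ \ (t\in[s]),\qquad q_{j,\tau}(s+1)=1.$$

The *chain* $H_{j,\tau}$ is the AND of $s+1$ new variables, one for each *stage* $t=0,\dots,s$. The variable of stage $t$ has probability $q_{j,\tau}(t)/q_{j,\tau}(t+1)$. Since $0\le\alpha_{j,\tau}(t)\le w-1$, this probability is at most $1/2$, and at stage 0 it is at most $\eta$. The variables of stages $t,\dots,s$ are all 1 with probability $q_{j,\tau}(t)$.

Put
$$r_0=\eta^wg^{-w^2(s+1)},\qquad r_t=g^{-w^2(s+1-t)-(w-1)}\quad(t\in[s]).$$
Every tuple has $\prod_jq_{j,\tau_j}(0)=r_0$. A matched tuple has $\prod_jq_{j,\tau_j}(t)=r_t$ for all $t\in[s]$. A mismatched tuple has
$$\prod_jq_{j,\tau_j}(t)\le r_t/g\quad\text{for at least $s/8$ values of }t\in[s].\tag{4}$$

Set $R=P/r_0$. Each chain variable of stage $t$ has cost $C_t$, where
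$$C_0=P,\qquad C_t=Rr_t/s\quad(t\in[s]).$$
These costs are integers and are at least $P$. They satisfy $C_{t+1}\ge2C_t$ for $1\le t<s$.

**The formula.** The variables of $\phi$ keep their costs and probabilities. Define
$$G=\bigwedge_{j=1}^w\ \bigvee_{x\in X_j}\Big(x\wedge\bigvee_{\tau\ni x}H_{j,\tau}\Big).$$
Each term has exactly one variable in $X_j$, so $G$ is read-once. The stated size bounds follow from $w=O(k)$ and $s=O(k\log Q)$.

Say that a tuple is *verified* if, for every $j$, both the chain $H_{j,\tau_j}$ and the class-$j$ variable of $\tau_j$ are verified. Then $G$ is verified exactly when some tuple is.

**Property 1.** Suppose that $v$ terms of $\phi$ are true. For each such term $\tau$, its $w$ chains $H_{1,\tau},\dots,H_{w,\tau}$ are all true with probability $r_0$, independently of the other terms. Since $r_0M\le1$, this happens for some true term with probability
$$1-(1-r_0)^v\ge r_0v/2.$$
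Taking expectations gives $\Pr[G=1]\ge r_0/(2P)=1/(2R)$.

**YES case.** Run the strategy of Lemma 4. For each verified term, test its $w$ chains stage by stage, abandoning that term at the first 0.

Stage $t$ is reached with probability $r_0/r_t$. Once reached, it takes at most two tests in expectation. The expected cost per verified term is therefore at most
$$2P+\sum_{t=1}^s 2\,\frac{r_0}{r_t}\cdot\frac{Rr_t}{s}=4P .$$
The total expected cost is at most $5P\,\mathbb EV$. By the calculation for Property 1, the success probability satisfies $\gamma\ge r_0\mathbb EV/2\ge1/(2R)$. This proves Property 2.

**NO case.** Let $S$ be deterministic with $\operatorname{cost}(S)\ge1$. Call a chain *open* if its stage-0 variable is 1. If $S$ verifies $G$, then one of the following three events occurs.

*(a) $S$ verifies a matched tuple.*

Define a randomized strategy $S'$ for $\phi$. It draws the chain variables privately and simulates $S$. Whenever $S$ tests a variable of a chain $H_{j,\tau}$, the strategy $S'$ tests all untested variables of $\tau$. This costs at most $P$, so $\operatorname{cost}(S')\le\operatorname{cost}(S)$.

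Apply Lemma 3 to the variables in the $w$ chains of $\tau$, with $\mathcal A$ the event that $\tau$ is true. It gives
$$\Pr[S\text{ verifies }(\tau,\dots,\tau)]\le r_0\Pr[S'\text{ verifies }\tau].$$
Summing over $\tau$ and using Lemma 4, event (a) has probability at most $10\operatorname{cost}(S)/(gR)$.

*(b) $S$ verifies a tuple, and some chain outside that tuple is open.*

There are $M^w$ tuples and $wM$ chains. By a union bound, event (b) has probability at most
$$M^wr_0\cdot wM\eta\le\frac1{gR}\le\frac{\operatorname{cost}(S)}{gR}.$$

*(c) The open chains are exactly the $w$ chains of a mismatched tuple, and $S$ verifies that tuple.*

Condition on values of all stage-0 variables for which the open chains form a mismatched tuple. Let $\beta$ be the conditional probability that $S$ verifies this tuple. For $t\in[s]$, let $\mathcal T_t$ be the event that $S$ tests a variable of stage at least $t$ in one of its chains.

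By Lemma 3 and (4), the conditional probability of $\mathcal T_t$ is at least $g\beta/r_t$ for at least $s/8$ values of $t$.

The stage costs at least double from one stage to the next. So on every run, the most expensive variable tested in these chains costs at least $\frac12\sum_{t=1}^sC_t\mathbf 1_{\mathcal T_t}$. The conditional expected cost is therefore at least
$$\frac12\cdot\frac s8\cdot\frac{gR\beta}{s}=\frac{gR\beta}{16}.$$
Averaging over the conditioning, event (c) has probability at most $16\operatorname{cost}(S)/(gR)$.

Adding the three bounds proves Property 3. ∎

## 5. Proof of Theorem 1

### From searching to evaluation

Let $\Gamma$ be the total cost of the variables of $G$. Let $F$ be the OR of $L=8R\Gamma$ independent copies of $G$. It is read-once and has depth 6.

In the YES case, run the strategy of Lemma 5 on successive copies until one is verified. If none is verified, test everything. This gives
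$$\mathrm{OPT}(F)\le10R+L\Gamma e^{-L/(2R)}=10R+8R\Gamma^2e^{-4\Gamma}\le11R.\tag{5}$$

In the NO case, we still have $\Pr[F=1]\ge1-e^{-4\Gamma}\ge1/2$. Whenever $F=1$, a strategy that evaluates $F$ must verify some copy of $G$. Its behavior on any one copy is a randomized strategy for $G$, with the other copies supplying the randomness. Summing Property 3 of Lemma 5 over the copies gives
$$\mathrm{OPT}(F)\ge gR/54.\tag{6}$$

### Unit costs and fair coins

We need a form of the observation in [8] that identical sibling leaves can be tested consecutively. We include a proof.

**Lemma 6.** *Suppose a function depends on $v_1,\dots,v_b$ only through their OR, and each $v_i$ has cost $c$ and probability $p$. Replace them by one variable $v$ with probability $p'=1-(1-p)^b$ and cost $cp'/p$. Then $\mathrm{OPT}$ is unchanged. The same holds for AND, with the roles of 0 and 1 exchanged.*

*Proof.* A test of $v$ can be simulated by testing the $v_i$ until a 1 appears. This has expected cost $cp'/p$.

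Conversely, take an optimal strategy $S$ for the original instance. We may assume that it tests none of the $v_i$ after finding a 1 among them. By symmetry, we may also assume that it tests them in index order.

Privately draw $J$ from the distribution of the first index holding a 1, conditioned on there being one. Simulate $S$, answering 0 for $v_1,\dots,v_{J-1}$. If $S$ asks for $v_J$, test $v$ and return its value. If that value is 0, answer 0 for all later $v_i$.

The answers have the correct distribution. The simulation also determines the function: if it never tests $v$, then both values of the OR are consistent with what $S$ saw.

Finally, $S$ finds a 1 among the $v_i$ exactly when $v$ is tested and equals 1. Hence
$$p'\Pr[v\text{ is tested}]=p\,\mathbb E[\text{number of $v_i$ tested by }S],$$
and the two expected costs agree. ∎

Let $F$ have $n_0$ variables, with costs $c_i$, probabilities $p_i\le1/2$, and total cost $\Gamma_0$. Put $\Lambda=n_0\Gamma_0$. For each $i$, choose the integer $a_i\ge1$ with
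$$\Lambda c_i\le2^{a_i}p_i<2\Lambda c_i .$$
Let $b_i$ be the least integer such that $p_i':=1-(1-2^{-a_i})^{b_i}\ge p_i$. Then $b_i\le2^{a_i}$ and
$$0\le p'_i-p_i\le2^{-a_i}\le p_i/\Lambda.$$

Replace variable $i$ by an OR of $b_i$ ANDs, each on $a_i$ new fair bits of unit cost. The resulting formula $F'$ is read-once and has depth at most 8.

By Lemma 6, applied first to the ANDs and then to the OR, the $i$-th gadget is equivalent to a single variable with probability $p_i'$ and cost
$$2(1-2^{-a_i})\,2^{a_i}p'_i\in[\Lambda c_i,\ 8\Lambda c_i].$$

With the original costs, changing the probabilities from $p$ to $p'$ changes any strategy's expected cost by at most $\Gamma_0\sum_i(p_i'-p_i)\le1/2$. Since $\mathrm{OPT}(F)\ge1$, we obtain
$$\tfrac12\Lambda\,\mathrm{OPT}(F)\le\mathrm{OPT}(F')\le12\Lambda\,\mathrm{OPT}(F).$$
Combining this with (5) and (6),
$$\text{YES: }\ \mathrm{OPT}(F')\le132\,\Lambda R,\qquad\qquad\text{NO: }\ \mathrm{OPT}(F')\ge \frac{g}{108}\,\Lambda R .$$

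### Parameters

The gap is $\Omega(g)$. The running time of the reduction and the number $n$ of variables of $F'$ are at most
$$Q^{O(k^3\log g)}\le m^{g^{c}}$$
for an absolute constant $c$.

For constant $g$, the reduction runs in polynomial time. This proves NP-hardness for every constant factor.

For $g=\lceil\log m\rceil$, the reduction runs in quasi-polynomial time and $\log n\le g^{c+1}$. With $\delta=1/(c+2)$ we have $(\log n)^\delta=o(g)$. This proves the first claim of (b).

Finally, suppose that a polynomial-time testing algorithm has the ratio in (a) or (b). On $F'$ it always makes between 1 and $n$ tests. Running it on $O(n^2)$ random inputs therefore estimates its expected cost within a factor of 2, with probability at least $2/3$. This distinguishes YES from NO, taking $g$ to be a sufficiently large constant in case (a).

In case (b), this is the stated conclusion. In case (a), it gives $\mathrm{NP}\subseteq\mathrm{BPP}$, and hence $\mathrm{NP}=\mathrm{RP}$ by self-reducibility of SAT. ∎

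## 6. Proof of Theorem 2

Notation in this section is independent of Sections 3–5. For both classes, the natural recursion over partial assignments computes $\mathrm{OPT}$ in polynomial space. It remains to prove hardness.

A *subset-sum game* consists of pairs of nonnegative integers $\{a_t,a_t'\}$ for $t\in[m]$, and a target $T\ge1$. Players $\forall$ and $\exists$ move alternately, choosing a number from the $t$-th pair at move $t$. Player $\exists$ wins if the chosen numbers sum to $T$. Deciding whether $\exists$ has a winning strategy is PSPACE-complete ([7], building on [15]).

We pass through a stochastic *covering problem*. Each item has a weight, a cost and a success probability. A *covering strategy* tests items until the successful tested items have total weight at least a target $\Theta$. Items with probability 1 are called *sure*, but they must still be tested to count. Let $K$ be the minimum expected cost.

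**Lemma 7.** *From a subset-sum game one can compute, in polynomial time, rationals $K_0$ and $\xi\in(0,1)$ and a covering instance whose sure items suffice to reach $\Theta$, such that:*

1. *If $\exists$ wins the game, then $K\le K_0$.*
2. *Every covering strategy of cost less than $K_0+\xi$ yields, by simulation, a winning strategy for $\exists$.*

*Proof.* Put
$$A=1+T+\sum_t(a_t+a_t'),\qquad W_t=10^{m+1-t}A,\qquad \Theta=T+\sum_tW_t,\qquad \kappa=\frac{3^{-m}}{2mA}.$$
Let $p_t=1/2$ at moves of $\forall$, and $p_t=1-\kappa$ at moves of $\exists$. Put $s_t=1-(1-p_t)^2$ and $s=\prod_ts_t$.

There are three items at each *level* $t\in[m]$, and one filler item.

| Item | Weight | Probability | Primary cost | Secondary cost |
|---|---|---|---|---|
| $u_t$ | $W_t+a_t$ | $p_t$ | $100^{m-t}$ | $p_ta_t\prod_{j>t}s_j$ |
| $u_t'$ | $W_t+a_t'$ | $p_t$ | $100^{m-t}$ | $p_ta'_t\prod_{j>t}s_j$ |
| $b_t$ | $2W_t$ | $1$ | $10\cdot100^{m-t}$ | $0$ |
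| filler | $T$ | $1$ | $0$ | $T+1$ |

Let $d$ be a common denominator, of polynomial bit length, for the probabilities of all outcomes. Put $H=d(T+1)$. An item's cost is $H$ times its primary cost, plus its secondary cost.

Call a strategy *canonical* if, apart from the filler, it processes the levels in order as follows. At level $t$ it tests one of $u_t,u_t'$, and it tests the other if the first fails. After a success it moves to the next level. After two failures it tests $b_t$ and stops. All canonical strategies have the same expected primary cost $K_1$.

**Only canonical strategies minimize the primary cost.** For this purpose the filler is free. Once it is included, the small weights $a_t,a_t'$ do not affect whether the target is reached.

Let $\Pi_t$ be the problem on levels $t,\dots,m$, with primary costs, with the small weights ignored, and with target $\sum_{j\ge t}W_j$. We show by downward induction that every optimal strategy for $\Pi_t$ is canonical. Write $c=100^{m-t}$. An optimal strategy has three properties.

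- It must obtain a success at level $t$, because all later levels together weigh less than $W_t$.
- After $u_t$ or $u_t'$ succeeds, it makes no more tests at level $t$. Either it has finished, or it can finish by testing $b_{t+1}$ at cost $c/10$.
- It tests $b_t$ only after both $u_t$ and $u_t'$ have failed. While one of them is untested, testing it and then $b_{t+1}$ or $b_t$ as needed costs at most $c+c/10+5c<10c$ in expectation.

Its expected cost at level $t$ therefore equals that of a canonical strategy. Conditioned on any outcome of $(u_t,u_t')$ other than a double failure, it collects exactly $W_t$ at level $t$. Its remaining tests must then solve $\Pi_{t+1}$.

After a double failure, a canonical strategy pays nothing at later levels, so an optimal strategy must also pay nothing there. Hence it cannot test a later level before its first success at level $t$, since any such history is consistent with a double failure. The induction hypothesis now shows that it is canonical.

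Expected primary costs are multiples of $1/d$. Every non-canonical strategy therefore has total cost at least $HK_1+T+1$.

**The secondary cost encodes the game.** Consider a canonical strategy. Let $\mathcal S$ be the event that no level has a double failure, so that $\Pr[\mathcal S]=s$. On $\mathcal S$, let $\beta_t\in\{a_t,a_t'\}$ be the small weight collected at level $t$, and put $\Sigma=\sum_t\beta_t$.

By the choice of costs, the expected secondary cost at level $t$ is $\mathbb E[\beta_t\mathbf 1_{\mathcal S}]$. The filler is needed exactly when $\mathcal S$ occurs and $\Sigma<T$. So the expected secondary cost is at least
$$s\big(T+\mathbb E[X\mid\mathcal S]\big),\qquad\text{where } X=\Sigma-T+(T+1)\mathbf 1_{\Sigma<T}.$$
Equality holds if the filler is tested only when needed. We have $X=0$ if $\Sigma=T$, and $1\le X\le A$ otherwise.

Condition on $\mathcal S$ and on the earlier levels. The item tested first at level $t$ is then the one collected with probability $1/(2-p_t)$. This equals $2/3$ at a move of $\forall$, and it is at least $1-\kappa$ at a move of $\exists$.

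If $\exists$ has a winning strategy, always test first the item that it prescribes. Then $\mathbb E[X\mid\mathcal S]\le m\kappa A=3^{-m}/2$.

Conversely, a canonical strategy defines a strategy for $\exists$. At each of her moves, she chooses the item tested first. Each choice of $\forall$ is simulated by making that item the one collected. If this strategy loses some play, then that play has conditional probability at least $3^{-m}$, so $\mathbb E[X\mid\mathcal S]\ge3^{-m}$.

The lemma follows with $\xi=s3^{-m}/2$ and $K_0=HK_1+sT+\xi$. ∎

### Linear threshold functions

Write $w_i$ for the item weights and $C$ for the total item cost. Let $\omega$ be the total weight of all successful items, tested or not.

Give each sure item a small positive failure probability. Call an input *typical* if all formerly sure items succeed. Using polynomially many bits, we can arrange that $C\Pr[\text{not typical}]\le\xi/20$.

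Consider the threshold function $[\omega\ge\Theta]$. On typical inputs, any strategy that evaluates it contains a covering strategy. Conversely, every covering strategy extends to a strategy that evaluates it. Hence $|\mathrm{OPT}-K|\le\xi/20$, and by Lemma 7 the value of $\mathrm{OPT}$ decides the game.

### Depth three

Keep the perturbed probabilities. Every outcome of the items now has probability at least some $\nu>0$ of polynomial bit length. Fix an integer $J\ge(C+1)/\nu$, and define
$$F_J=z\vee\bigwedge_i(v_i\vee y_i).$$
Here $v_i=1$ means that item $i$ *fails*, and $v_i$ has the cost of item $i$. The variable $y_i$ costs $2Jw_i$, and $z$ costs $J(2\Theta-1)$.

For now, let $z$ and all $y_i$ equal 1 with probability 1, while still requiring them to be tested. To verify $F_J$, a strategy must test $z$, or else test $y_i$ for every successful item $i$. So it spends at least
$$J\min(2\Theta-1,\,2\omega)\tag{7}$$
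on these variables. Let $B=\mathbb E\min(2\Theta-1,2\omega)$.

For an upper bound, run an optimal covering strategy on the $v_i$, testing all of them if a formerly sure item fails. Then take the cheaper of the two options in (7). The expected cost is at most $JB+K+\xi/20$.

For a lower bound, consider any strategy of cost less than $JB+C+1$. It must pay exactly (7) on every input, since an overpayment on one input adds at least $J\nu\ge C+1$ to its expected cost. It therefore tests $z$ exactly when $\omega\ge\Theta$.

Before it tests $z$, it must already have seen successful items of total weight at least $\Theta$. Otherwise it would also test $z$ on the input where all unseen items fail. So on typical inputs, its tests of the $v_i$ contain a covering strategy. Its cost is thus at least $JB+K-\xi/20$.

Now give $z$ and the $y_i$ positive failure probabilities, small enough to change the cost of every strategy by at most $\xi/20$. Polynomially many bits suffice. All probabilities now lie in $(0,1)$, and
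$$|\mathrm{OPT}(F_J)-JB-K|\le\xi/10 .$$
Therefore $2\,\mathrm{OPT}(F_J)-\mathrm{OPT}(F_{2J})$ is within $3\xi/10$ of $K$. Two values of $\mathrm{OPT}$ thus decide the game.

### Testing algorithms

In either construction, an optimal polynomial-time testing algorithm yields a polynomial-time covering strategy of cost at most $K+\xi/5$. By Lemma 7, this gives a winning strategy for $\exists$ whenever one exists.

Checking that this strategy wins every play is in coNP, so $\mathrm{PSPACE}=\mathrm{coNP}$. If $a_t=a_t'$ at every move of $\forall$, a single play decides the game. Such games include Subset Sum, so $\mathrm P=\mathrm{NP}$. Together these give $\mathrm P=\mathrm{PSPACE}$. ∎

## 7. Remaining questions

We give no new upper bound, so a large gap remains between the lower bound $(\log n)^\delta$ and the ratio $n$. The main question is now whether read-once formulas admit a polylogarithmic approximation. We also do not know whether depth three admits a constant-factor approximation.
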